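\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{result}[theorem]{Result}
\newcommand{\Proof}{\noindent{\sc Proof. }}
\newcommand{\qed}{\hfill\rule{2.5mm}{3mm}\par\medskip}
\newcommand{\GF}{\mathrm{GF}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\disc}{\mathrm{disc}}

\title{Linear sets of internal points of a conic and semifield flocks of $\PG(3,q^n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a $\GF(q)$-linear set of rank $n$ consisting of internal points of a conic of $\PG(2,q^n)$, $q\geq5$ odd, lies on a line. It follows that a semifield flock whose kernel is not $\GF(3)$ is linear or a Kantor--Knuth flock. In particular, semifield flocks, translation ovoids of the parabolic quadric of $\PG(4,q^n)$ and rank two commutative semifields are classified in every characteristic $p\geq5$. Previously this was known for $n\leq4$, or when $q$ is larger than a quadratic function of $n$. The examples of Cohen and Ganley show that the bound $q\geq5$ is best possible.
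\end{abstract}

\section{Introduction}

In \cite{SzW}, Sz\H onyi and Weiner described the multisets of $\PG(2,q)$ that meet almost all lines in $k$ mod $p$ points. They read off the geometry from the greatest common divisor of $X^q-X$ and a polynomial depending on a parameter. A large common divisor gives a multiple root of a resultant-like determinant, and the multiplicities are then compared with degrees. Here a similar determinant appears for additive polynomials, with the parameter running over the tangents of a conic, and we apply it to the classification of semifield flocks.

A {\it flock} of the quadratic cone $X_0X_1=X_2^2$ of $\PG(3,q^n)$ is a partition of the cone minus its vertex into $q^n$ conics. It is {\it linear} if the planes of the conics share a line. It is a {\it semifield flock} if, in suitable coordinates, these planes are
\begin{equation}\label{planes}
xX_0-f(x)X_1+g(x)X_2+X_3=0,\qquad x\in\GF(q^n),
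\end{equation}
with $f$ and $g$ additive. The largest subfield over which both $f$ and $g$ are linear is the {\it kernel}. For odd $q$ and additive $f,g$, the planes (\ref{planes}) define a flock if and only if
\begin{equation}\label{cond}
g(x)^2+4xf(x)\ \mbox{ is a non-square in $\GF(q^n)$ for every }x\neq0.
\end{equation}
The choice $g=0$, $f(x)=mx^\sigma$, where $m$ is a non-square and $\sigma\neq1$ is a field automorphism, gives the {\it Kantor--Knuth flocks}.

The problem of finding all pairs satisfying (\ref{cond}) goes back to the 1982 paper of Cohen and Ganley \cite{CG} on commutative semifields. Apart from the linear and Kantor--Knuth flocks, all known examples have kernel $\GF(3)$. We prove that this is necessarily so.

\begin{theorem}\label{main}
Let $q\geq5$ be odd and let $f,g$ be $\GF(q)$-linear maps of $\GF(q^n)$ satisfying {\rm(\ref{cond})}. Then the functions $x$, $f(x)$ and $g(x)$ are linearly dependent over $\GF(q^n)$.
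\end{theorem}

Geometrically, a $\GF(q)$-linear set of rank $n$ contained in the set of internal points of a conic of $\PG(2,q^n)$ is collinear.

\begin{theorem}\label{flocks}
In odd characteristic, a semifield flock whose kernel is not $\GF(3)$ is linear or a Kantor--Knuth flock. In particular, this holds for every semifield flock in characteristic $p\geq5$.
\end{theorem}

Blokhuis, Lavrauw and Ball \cite{BLB} obtained this conclusion for $q\geq4n^2-8n+2$, and Lavrauw \cite{L} roughly halved the bound for prime $q$; see Result \ref{earlier}. Their arguments use only a subplane of order $q$ in the linear set and, for a given $q$, cover finitely many $n$. We use the whole linear set and need no assumption on $n$.

\begin{remark}
{\em Theorem \ref{main} fails for $q=3$ and every $n\geq3$, see Example \ref{three}. We do not classify the flocks with kernel $\GF(3)$. Since semifield flocks in even characteristic are linear (Johnson \cite{J}), this is the only case that remains open.}
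\end{remark}

Semifield flocks are equivalent to several other objects. In Section 4 we deduce the following.

\medskip
\noindent{\bf Corollary \ref{ovoids}} {\em A translation ovoid of $Q(4,p^h)$, $p\geq5$ prime, is an elliptic quadric or a Kantor ovoid.}

\medskip
\noindent{\bf Corollary \ref{semifields}} {\em A commutative semifield of odd order which is two-dimensional over its middle nucleus, and whose centre is not $\GF(3)$, is isotopic to a Dickson semifield.}

\section{The algebraic background}

We begin by attaching a resultant to the pair $f,g$ and collecting the identities it satisfies. The section ends with a lemma on hyperplane sections of quadrics. We will need one result on directions.

\begin{result}[\cite{BBBSS}, \cite{B}]\label{directions}
Let $F$ be a map from $\GF(p^h)$ to itself with $F(0)=0$. Let $s$ be the largest power of $p$ such that every line whose slope is determined by two points of the graph of $F$ meets the graph in a multiple of $s$ points. If $s>3$, then $\GF(s)$ is a subfield and $F$ is $\GF(s)$-linear.
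\end{result}

Let $f,g$ be as in Theorem \ref{main}. Enlarging $q$ preserves the hypotheses, so {\it in Sections 2 and 3 we assume that $\GF(q)$ is the kernel}. Any three $\GF(q)$-linear maps of $\GF(q^n)$ are dependent if $n\leq2$, so {\it we also assume that $n\geq3$}.

Regard $f$ and $g$ as polynomials and put
$$u(X,Z)=XZ^2+g(X)Z-f(X),\qquad v_x(Z)=u(x,Z).$$
Then $V=\{v_x:x\in\GF(q^n)\}$ is an $n$-dimensional $\GF(q)$-space. By (\ref{cond}), its non-zero elements are irreducible quadratic polynomials over $\GF(q^n)$.

Fix a basis $\varepsilon_1,\dots,\varepsilon_n$ of $\GF(q^n)$ over $\GF(q)$. Let $\ell_0(Z)$ be the row vector $(v_{\varepsilon_1}(Z),\dots,v_{\varepsilon_n}(Z))$, and obtain $\ell_j(Z)$ from it by raising all coefficients to the power $q^j$. Thus $\ell_{j+n}=\ell_j$. Let $\F$ be the algebraic closure of $\GF(q)$, let $t$ be an indeterminate, and write
$$t_j=t^{q^j},\qquad T=t_{n-1},\qquad e=2(1+q+\dots+q^{n-2}).$$
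Note that $\deg T=(q-1)e/2+1$. Choose $\kappa\in\F$ with $\kappa^{q-1}=(-1)^{n-1}$. For row vectors $a$ and $b$ define
$$[a,b]=\kappa\det\big(a,\ \ell_1(t_1),\dots,\ell_{n-2}(t_{n-2}),\ b\big).$$
This is an alternating bilinear form. Its coefficients lie in $\F[t^q]$ and have degree at most $e-2$ in $t$. Our main object is
$$r=[\ell_0(t),\ell_{n-1}(T)]\in\F[t].$$
It is the additive counterpart of the resultant of $u(X,t)$ and $X^{q^n}-X$ (for such determinants see Csajb\'ok \cite{Cs}). Part (2) of the next lemma corresponds to the multiplicity estimate behind \cite[Result 2.1]{SzW}.

\begin{lemma}\label{resultant}
The polynomial $r$ has the following properties.
\begin{itemize}
\item[(1)] It has degree $qe+2$ and is coprime to $t^{q^n}-t$.
\item[(2)] If $\tau\in\F$ and $\gcd(u(X,\tau),X^{q^n}-X)$ has degree $q^w$, then $\tau$ is a root of $r$ of multiplicity $(q^w-1)/(q-1)$.
\item[(3)] It divides $[\ell_0(t),\ell_0(t_n)]$.
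\item[(4)] It has a simple root.
\end{itemize}
\end{lemma}

\Proof The Moore determinant $\det(X_i^{q^j})$, $1\leq i\leq n$, $0\leq j\leq n-1$, is the product of the non-zero linear forms over $\GF(q)$ in $X_1,\dots,X_n$, one from each class of proportional forms. The entries of $\ell_j(t_j)$ are $v_{\varepsilon_i}(t)^{q^j}$. So, up to a non-zero constant, $r$ is the product of the $v_x(t)$, where $x$ runs over $\GF(q^n)^*/\GF(q)^*$. These factors are irreducible quadratics, which gives (1). Each factor has simple roots, and the degree of the greatest common divisor in (2) is the number of $x$ with $v_x(\tau)=0$. This gives (2).

The determinant $\det(X_i^{q^j})$ with $j\in\{0,\dots,n-2,n\}$ is also divisible by every non-zero linear form over $\GF(q)$, and hence by the Moore determinant. Substituting $X_i=v_{\varepsilon_i}(t)$ yields (3).

Suppose that $r$ has no simple root. Two irreducible quadratics with a common root are proportional. So, by (2), for every $x\neq0$ there are at least $q^2-1$ non-zero elements $x'$ with $f(x')/x'=f(x)/x$ and $g(x')/x'=g(x)/x$. Hence, for each $\lambda\in\GF(q^n)$, the number $s$ of Result \ref{directions} belonging to $f+\lambda g$ is at least $q^2$, and $f+\lambda g$ is $\GF(s)$-linear. There are fewer than $q^n$ subfields, so two values of $\lambda$ give the same $s$. Then $f$ and $g$ are $\GF(s)$-linear, although $\GF(q)$ is the kernel. This proves (4). \qed

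A prime will denote differentiation. Write
$$[\ell_0(t),\ell_{n-1}(Z)]=AZ^2+BZ+C,\qquad D=B^2-4AC,\qquad \varphi=2AT+B,$$
$$y=[\ell_0(t),\ell_0'(t)],\qquad z=[\ell_{n-1}(T),\ell_{n-1}'(T)].$$
Then $r=AT^2+BT+C$ and $z\in\F[t^q]$. The Wronskian of two quadratics has degree at most $2$. Since $e-2+2\deg T=qe$, we have
\begin{equation}\label{degrees}
\deg A,\ \deg B,\ \deg C,\ \deg y\leq e,\qquad \deg D\leq2e,\qquad \deg z\leq qe.
\end{equation}

\begin{lemma}\label{identities}
There is a polynomial $h\in\F[t]$ such that
\begin{itemize}
\item[(1)] $D=\varphi^2-4Ar$,
\item[(2)] $yz=r\varphi'-r'\varphi$,
\item[(3)] $r'=2rh-\varphi^q$,
\item[(4)] $y'\equiv2yh\pmod r$.
\end{itemize}
Moreover, $yz$ does not vanish at a simple root of $r$. In particular, $yz\neq0$.
\end{lemma}

\Proof Part (1) is immediate. The form $[\ ,\ ]$ factors through a two-dimensional quotient, so
$$[a_1,a_2][b_1,b_2]=[a_1,b_1][a_2,b_2]-[a_2,b_1][a_1,b_2].$$
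Take $a_1=\ell_0(t)$, $a_2=\ell_0'(t)$, $b_1=\ell_{n-1}(T)$ and $b_2=\ell_{n-1}'(T)$. Then $[a_1,b_1]=r$ and $[a_1,b_2]=\varphi$. As $t_1,\dots,t_{n-1}$ have derivative zero, $[a_2,b_1]=r'$ and $[a_2,b_2]=\varphi'$. This is (2).

Raise the coefficients of $AZ^2+BZ+C$ to the power $q$. In the defining determinant every index increases by one, and the last row becomes $\ell_0(Z)$. Moving this row to the top, the choice of $\kappa$ gives
$$A^qZ^2+B^qZ+C^q=[\ell_0(Z),\ell_{n-1}(T)].$$
Hence $r=A^qt^2+B^qt+C^q$, while $r^q=A^qt_n^2+B^qt_n+C^q$. So $r'=2A^qt+B^q$. Also $\varphi^q=2A^qt_n+B^q$, and therefore
$$2(r^q-r)=(t_n-t)(r'+\varphi^q).$$
By Lemma \ref{resultant} (1), $h=(r^{q-1}-1)/(t_n-t)$ is a polynomial, and (3) follows.

We have $y'=[\ell_0(t),\ell_0''(t)]$, so Taylor's formula gives
\begin{equation}\label{taylor}
2[\ell_0(t),\ell_0(Z)]=(Z-t)\big(2y+(Z-t)y'\big).
\end{equation}
Put $Z=t_n$. By Lemma \ref{resultant} (1) and (3), $r$ divides $2y+(t_n-t)y'$. Multiplying by $h$ and using $(t_n-t)h\equiv-1\pmod r$, we obtain (4).

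Finally, at a simple root of $r$ we have $r'\neq0$. There $\varphi\neq0$ by (3), and $yz\neq0$ by (2). \qed

From now on $\Omega$ is the algebraic closure of $\F(t)$. A form on a vector space over $\Omega$ is called a {\it square} if it is the square of a form with coefficients in $\Omega$. The next lemma is a version of Bertini's theorem in which an inseparable parameter replaces the generic one.

\begin{lemma}\label{bertini}
Let $K$ be a subfield of $\Omega$ and let $\tau\in\Omega$ be purely inseparable over $K$, of degree at least $5$. Let $W$ be an $\Omega$-space of dimension at least $3$, defined over $K$. Let $\alpha,\beta,\gamma$ be linear forms on $W$, defined over $K$, whose span $L$ has dimension at least $2$. Let $\Theta$ be a product of quadratic forms on $W$, each defined over $K$. Assume that $\Theta$ is a non-zero square on the hyperplane $\alpha\tau^2+\beta\tau+\gamma=0$.
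\begin{itemize}
\item[(1)] If $\dim L=3$, then $\Theta$ or $\Theta\cdot(\beta^2-4\alpha\gamma)$ is a square on $W$.
\item[(2)] If $\dim L=2$, then $\Theta$ is a square times a (possibly empty) product of pairwise non-proportional elements of $L$.
\end{itemize}
\end{lemma}

\Proof We may replace $K$ by its separable closure, as this does not change the degree of $\tau$. The characteristic is odd, so the irreducible factors of $\Theta$ over $\Omega$ are now defined over $K$. Let $G_1,\dots,G_m$ be those of odd multiplicity. Their product is a square on the hyperplane. We have to show that each $G_i$ is proportional to $\beta^2-4\alpha\gamma$ if $\dim L=3$, and lies in $L$ if $\dim L=2$.

On a sufficiently general three-dimensional subspace defined over the infinite field $K$, the $G_i$ remain irreducible and pairwise non-proportional, $\dim L$ is unchanged, and a factor violating the assertion still violates it. So we may work in a projective plane, where the $G_i$ define distinct lines and non-singular conics ${\cal C}_i$. Let $\ell$ be the line $\alpha\tau^2+\beta\tau+\gamma=0$. Since $1,\tau,\tau^2$ are independent over $K$ and $\dim L\geq2$, this line is not defined over $K$, so it is not one of the ${\cal C}_i$. It meets their union with even multiplicity at every point.

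{\it First we show that each ${\cal C}_i$ is a conic tangent to $\ell$, unless $\dim L=2$ and $G_i\in L$.} Suppose that some $P\in{\cal C}_i\cap\ell$ is not a common zero of $\alpha,\beta,\gamma$. Then $\tau$ has degree at most $2$ over the field of definition $K(P)$ of $P$. Being purely inseparable in odd characteristic, $\tau$ lies in $K(P)$, and so $[K(P):K]\geq5$. By B\'ezout's theorem, a common point of two of our curves has degree at most $4$ over $K$. Hence $P$ lies on ${\cal C}_i$ only, and ${\cal C}_i$ is a conic tangent to $\ell$ at $P$. If there is no such $P$, then $\dim L=2$ and ${\cal C}_i$ meets $\ell$ only in the unique common zero of $L$. Then $G_i\in L$, or ${\cal C}_i$ is again a conic tangent to $\ell$.

Now let ${\cal C}_i$ be a conic tangent to $\ell$. Tangency of the line $\alpha Z^2+\beta Z+\gamma=0$ to ${\cal C}_i$ is an equation of degree at most $4$ in $Z$ over $K$. It has the root $\tau$, so it holds identically. We obtain infinitely many tangents of ${\cal C}_i$. They cannot be concurrent, so $\dim L=3$. They are also tangents of the conic $\beta^2-4\alpha\gamma=0$, which therefore equals ${\cal C}_i$. \qed

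\section{Proof of Theorem \ref{main}}

The proof has two parts. First we construct a polynomial of degree less than $\deg r$ that vanishes at every root of $r$ with at least the multiplicity given in Lemma \ref{resultant} (2). It must be zero, and this shows that two quadratic forms are proportional on a certain two-dimensional space. Then we extend this relation to the whole space, one dimension at a time.

\begin{proposition}\label{key}
We have $D^{(q+1)/2}=yz$.
\end{proposition}

\Proof By Lemma \ref{identities} (1), (2) and (3),
$$D^{(q+1)/2}\equiv\varphi^{q+1}-2Ar\varphi^{q-1}\pmod{r^2},\qquad
yz=\varphi^{q+1}+r(\varphi'-2\varphi h).$$
So $H=(D^{(q+1)/2}-yz)/r$ is a polynomial, and
$$H\equiv2\varphi h-\varphi'-2A\varphi^{q-1}\pmod r.$$
By (\ref{degrees}), $\deg H\leq(q+1)e-(qe+2)=e-2$.

Put $N=Dy'-\frac12D'y$, so that $\deg N\leq3e-1$. Modulo $r$ we have $D\equiv\varphi^2$ and $D'\equiv2\varphi\varphi'-4Ar'\equiv2\varphi\varphi'+4A\varphi^q$. Using Lemma \ref{identities} (4), we get
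\begin{equation}\label{congruence}
N\equiv2\varphi^2yh-y\varphi\varphi'-2Ay\varphi^q\equiv\varphi yH\pmod r.
\end{equation}
Each of the polynomials $N$, $\varphi yH$, $TN$ and $(BT+2C)yH$ has degree at most
\begin{equation}\label{count}
\deg T+3e-1=\frac{q+5}{2}\,e\leq qe<\deg r,
\end{equation}
because $q\geq5$. Hence (\ref{congruence}) is an equality, $N=\varphi yH$. Multiply it by $T$ and substitute $T\varphi=2r-(BT+2C)$. This gives
$$2r\,yH=TN+(BT+2C)yH.$$
By (\ref{count}), the right-hand side has degree less than $\deg r$, so $yH=0$. As $y\neq0$, we conclude that $H=0$. \qed

\begin{remark}
{\em The polynomials $H$ and $N$ were suggested by the chord and tangent construction on the curve $[\ell_0(X),\ell_{n-1}(Y)]=0$ of bidegree $(2,2)$, applied to a point and its Frobenius image. Counting degrees in this way is the idea of Manin's proof of Hasse's theorem \cite{M}. The use of derivatives to gain vanishing is in the spirit of St\"ohr and Voloch \cite{SV}.}
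\end{remark}

For a column vector $\xi\in\Omega^n$, the product $\ell_j(Z)\xi$ is a polynomial of degree at most $2$ in $Z$. Its three coefficients are linear forms in $\xi$, defined over $\F$. Let $L_j$ be their span and let $\Delta_j(\xi)$ be the discriminant of $\ell_j(Z)\xi$. Indices of $L_j$ and $\Delta_j$ are read modulo $n$. If $\xi\in\GF(q)^n$ is the coordinate vector of $x\neq0$, then
\begin{equation}\label{rational}
\Delta_j(\xi)=\disc(v_x)^{q^j}\neq0.
\end{equation}
On the hyperplane $\ell_j(t_j)\xi=0$ the form $\Delta_j$ is a square, namely
\begin{equation}\label{tangent}
\Delta_j(\xi)=\big(\ell_j'(t_j)\xi\big)^2.
\end{equation}
For $1\leq k\leq n-1$ let
$$W_k=\{\xi\in\Omega^n:\ \ell_j(t_j)\xi=0\ \mbox{ for }k\leq j\leq n-2\}.$$
This subspace is defined over $\F(t_k)$, and it has dimension $k+1$ since $r\neq0$. We have $W_1\subset W_2\subset\dots\subset W_{n-1}=\Omega^n$. Let $d_k$ be the dimension of the restriction of $L_{k-1}$ to $W_k$.

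\begin{proposition}\label{line}
None of the forms $\Delta_j$ vanishes identically on $W_1$. Furthermore, $d_1=2$ and $\Delta_{-1}\Delta_0$ is a square on $W_1$.
\end{proposition}

\Proof Define the vector $\xi_X$ by $b\,\xi_X=[\ell_0(X),b]$ for all row vectors $b$. Its entries are polynomials of degree at most $2$ in $X$ over $\F[t^q]$, and $\xi_X\in W_1$ for every $X\in\Omega$.

Consider $\xi_t\in\F[t]^n$ and specialise $t$ to a simple root $\tau$ of $r$. Since $y=\ell_0'(t)\xi_t$ does not vanish at $\tau$, we get a non-zero vector. Hence the rows $\ell_j(\tau^{q^j})$, $0\leq j\leq n-2$, are independent, and this vector spans their common kernel. The kernel also contains the coordinate vector of an element $x\neq0$ with $v_x(\tau)=0$. So (\ref{rational}) shows that $\Delta_j(\xi_t)\neq0$ for all $j$.

The value of $[a,b]$ depends only on the restrictions of $a$ and $b$ to $W_1$, and it is zero exactly when these are dependent. By (\ref{taylor}), $[\ell_0(t),\ell_0(Z)]$ is not the zero polynomial. Therefore $d_1=2$ and the vectors $\xi_X$ span $W_1$. As they depend polynomially on $X$, they represent infinitely many points of the projective line of $W_1$.

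We have $\Delta_{-1}(\xi_t)=D$ by definition, and $\Delta_0(\xi_t)=y^2$ by (\ref{tangent}). Squaring the identity of Proposition \ref{key} gives $D=cy^2$, where $c=z^2/D^q$ is a non-zero element of $\F(t^q)$. So $t$ is a root of $(\Delta_{-1}-c\Delta_0)(\xi_X)$, a polynomial of degree at most $4$ in $X$ over $\F(t^q)$. But $t$ has degree $q\geq5$ over this field, so the polynomial is zero. Hence $\Delta_{-1}=c\Delta_0$ on $W_1$. \qed

\begin{proposition}\label{lift}
For each $1\leq k\leq n-1$ there is a non-empty set $J\subseteq\{-1,0,\dots,k-1\}$ such that $\prod_{j\in J}\Delta_j$ is a square on $W_k$. If $d_k=2$, then we may take $J=\{-1,0,\dots,k-1\}$.
\end{proposition}

\Proof The case $k=1$ is Proposition \ref{line}. Assume the statement for some $k\leq n-2$.

Let $\Phi$ be the bijection of $\Omega^n$ raising each coordinate to the power $q$. Then $\ell_{j+1}(Z)\Phi(\xi)$ arises from $\ell_j(Z)\xi$ by raising the coefficients to the power $q$. In particular, $\Delta_{j+1}(\Phi(\xi))=\Delta_j(\xi)^q$. The space $W_{k+1}$ has the two hyperplanes
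$$W_k:\ \ell_k(t_k)\xi=0\qquad\mbox{and}\qquad\Phi(W_k):\ \ell_{n-1}(t_{n-1})\xi=0.$$
By Proposition \ref{line}, no $\Delta_j$ vanishes identically on either of them. The restriction of $L_k$ to $\Phi(W_k)$ has dimension $d_k$. Thus $d_{k+1}\geq d_k$, and in the same way $d_k\geq\dots\geq d_1=2$. So we can use Lemma \ref{bertini} with $W=W_{k+1}$, $K=\F(t_{k+1})$, $\tau=t_k$ and $\alpha Z^2+\beta Z+\gamma=\ell_k(Z)\xi$.

If $d_{k+1}=3$, apply part (1) of the lemma to $\Theta=\prod_{j\in J}\Delta_j$. It shows that $J$ or $J\cup\{k\}$ is a suitable set for $k+1$.

If $d_{k+1}=2$, then $d_k=2$, so $\Delta_{-1}\cdots\Delta_{k-1}$ is a square on $W_k$. Applying $\Phi$, we see that $\Delta_0\cdots\Delta_k$ is a square on $\Phi(W_k)$. By (\ref{tangent}), $\Delta_k$ is a square on $W_k$ and $\Delta_{-1}$ is a square on $\Phi(W_k)$. Hence $\Theta=\Delta_{-1}\Delta_0\cdots\Delta_k$ is a non-zero square on both hyperplanes. By part (2) of the lemma, on $W_{k+1}$ it is a square times a product of pairwise non-proportional forms from $L_k$. Since $d_k=d_{k+1}$, these forms stay non-zero and pairwise non-proportional on $\Phi(W_k)$, where their product is a square. So the product is empty, and $\Theta$ is a square on $W_{k+1}$. \qed

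\noindent{\bf Proof of Theorem \ref{main}.} Suppose that $x$, $f(x)$ and $g(x)$ are independent. Then $V$ contains three polynomials that are independent over $\GF(q^n)$, and every $L_j$ has dimension $3$. So every $\Delta_j$ has rank $3$ and is irreducible. By Proposition \ref{lift} with $k=n-1$, there are indices $0\leq i<j\leq n-1$ such that $\Delta_i$ and $\Delta_j$ are proportional.

Let $E$ be the subfield of $\GF(q^n)$ fixed by $x\mapsto x^{q^{j-i}}$. It is a proper subfield. By (\ref{rational}), the quadratic form $\delta(v)=\disc(v)/\disc(v_1)$ maps $V$ into $E$. Hence its bilinear form $\langle\ ,\ \rangle$ maps $V\times V$ into $E$. Let $U$ be the $E$-span of three elements of $V$ that are independent over $\GF(q^n)$. On $U$, $\delta$ is a ternary quadratic form over the finite field $E$, so $\delta(w)=0$ for some non-zero $w\in U$. The additive map $v\mapsto\langle v,w\rangle$ sends $V$ into $E$, and $|E|<|V|$. So $\langle v,w\rangle=0$ for some non-zero $v\in V$.

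As $w$ has discriminant zero, it is a scalar multiple of $(Z-\tau)^2$ with $\tau\in\GF(q^n)$, or it is a constant. The equation $\langle v,w\rangle=0$ says that $v(\tau)=0$ in the first case, and that $\deg v<2$ in the second. Both are impossible, because $v$ is an irreducible quadratic. \qed

\section{Flocks, ovoids and semifields}

To pass from Theorem \ref{main} to flocks we use a theorem of Thas.

\begin{result}[Thas \cite{T87}]\label{thas}
In odd characteristic, a flock of a quadratic cone whose planes have a common point is linear or a Kantor--Knuth flock.
\end{result}

\noindent{\bf Proof of Theorem \ref{flocks}.} Let $\GF(q)$ be the kernel, so that $q\geq5$. By Theorem \ref{main}, there is a triple $(a,b,c)\neq(0,0,0)$ with $ax-bf(x)+cg(x)=0$ for all $x$. The point $(a,b,c,0)$ lies on all the planes (\ref{planes}), and Result \ref{thas} applies. \qed

For comparison, we list the cases that were settled before.

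\begin{result}\label{earlier}
A semifield flock of $\PG(3,q^n)$ with kernel $\GF(q)$, $q\geq5$ odd, is linear or a Kantor--Knuth flock in each of the following cases.
\begin{itemize}
\item[(1)] {\em(Blokhuis, Lavrauw, Ball \cite{BLB})} $q\geq4n^2-8n+2$.
\item[(2)] {\em(Lavrauw \cite{L})} $q$ is a prime and $q>2n^2-(4-2\sqrt3)n+(3-2\sqrt3)$.
\item[(3)] {\em(Bloemen, Thas, Van Maldeghem \cite{BTV}; Lavrauw, Rodgers \cite{LR})} $n\leq4$. Here the values of $q$ not covered by {\rm(1)} and {\rm(2)} were treated by computer.
\end{itemize}
\end{result}

\begin{example}\label{three}
{\em (Cohen, Ganley \cite{CG}) Let $m$ be a non-square in $\GF(3^n)$, and put $f(x)=m^{-1}x+mx^9$ and $g(x)=x^3$. Then
$$g(x)^2+4xf(x)=m^{-1}x^2(1-mx^4)^2,$$
so (\ref{cond}) holds. For $n\geq3$ the functions $x$, $f(x)$ and $g(x)$ are independent. A further example, over $\GF(3^5)$, comes from the ovoid of Penttila and Williams \cite{PW}; see \cite{BLP}.}
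\end{example}

An {\it ovoid} of the parabolic quadric $Q(4,p^h)$ is a set of points meeting each line of the quadric exactly once. It is a {\it translation ovoid} if some group of collineations of the quadric fixes a point of the ovoid and all lines of the quadric through it, and acts regularly on the other points of the ovoid. The {\it Kantor ovoids} are those constructed in \cite{K} from a non-square and a field automorphism.

\begin{result}[Thas \cite{T97}, Lunardon \cite{Lu}]\label{corr}
Let $p$ be an odd prime. Translation ovoids of $Q(4,p^h)$ correspond, up to equivalence, to semifield flocks of $\PG(3,p^h)$. Linear flocks give the elliptic quadrics, and Kantor--Knuth flocks give the Kantor ovoids.
\end{result}

\begin{corollary}\label{ovoids}
A translation ovoid of $Q(4,p^h)$, $p\geq5$ prime, is an elliptic quadric or a Kantor ovoid.
\end{corollary}

\Proof Combine Result \ref{corr} with Theorem \ref{flocks}. \qed

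\begin{result}[Cohen, Ganley \cite{CG}; see also \cite{BL}]\label{cg}
A commutative semifield of odd order which is two-dimensional over its middle nucleus $M$ can be written as $M\times M$ with the product
$$(a,b)\circ(c,d)=\big(ad+bc+g(ac),\ bd+f(ac)\big),$$
where $f$ and $g$ are linear over the centre and satisfy {\rm(\ref{cond})} in $M$. A linear flock {\rm(\ref{planes})} gives a field, and a Kantor--Knuth flock gives an isotope of a Dickson semifield.
\end{result}

\begin{corollary}\label{semifields}
A commutative semifield of odd order which is two-dimensional over its middle nucleus, and whose centre is not $\GF(3)$, is isotopic to a Dickson semifield.
\end{corollary}

\Proof The kernel of the flock in Result \ref{cg} contains the centre, so Theorem \ref{flocks} applies. The flock is not linear, since a field coincides with its middle nucleus. \qed

\end{document}
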